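\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\M}{{\mathsf M}}
\newcommand{\LL}{{\mathsf L}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\inv}{^{-1}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\nnorm}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Cor}{Cor}

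\begin{document}

\title[Dual functions and polynomial correlations]
{Dual functions and a decomposition theorem for polynomial correlation sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every multiple correlation sequence with polynomial iterates of commuting measure preserving transformations is the sum of a nilsequence and a null sequence. This answers the polynomial form of a question of Frantzikinakis. The result holds more generally for transformations that generate a nilpotent group and for polynomials in several variables, with no hypothesis of ergodicity or independence. It follows from a criterion of van der Corput type, proved by means of dual functions. We give applications to correlations along the primes, to integer parts of real polynomials, and to sets of multiple return times.
\end{abstract}

\maketitle

\section{Introduction}

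\subsection{Multiple correlation sequences}
Since Furstenberg's work on Szemer\'edi's Theorem, questions about patterns in dense sets of integers have been studied through sequences such as
\begin{equation}
\label{eq:AP}
\int f_0(x)f_1(T^nx)\cdots f_k(T^{kn}x)\,d\mu(x)\ ,
\end{equation}
where $T$ preserves the probability measure $\mu$. For $k=1$, the spectral theorem and Wiener's Lemma split this sequence into an almost periodic part and a part that tends to zero in density. For larger $k$ no spectral theorem is available, and almost periodic sequences have to be replaced by nilsequences.

We work with sequences indexed by $\Z^r$. Let $(S^n\colon n\in\Z^r)$ be an action by translations on a $d$-step nilmanifold $Z$, let $z\in Z$ and let $F$ be continuous on $Z$. The sequence $(F(S^nz))$ is called a \emph{basic $d$-step nilsequence}, and uniform limits of such sequences are called \emph{$d$-step nilsequences}. A bounded sequence $e$ is \emph{null} if the averages of $|e|$ tend to $0$ along every F\o lner sequence.

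Bergelson, Host and Kra~\cite{BHK} proved that for ergodic $T$, the sequence~\eqref{eq:AP} is the sum of a nilsequence and a null sequence. Leibman extended this to polynomial iterates~\cite{L10}, and then to nonergodic systems and several variables~\cite{L15}. These proofs reduce to the case that the system itself is a nilsystem, and this is not possible when there are several transformations.

For commuting transformations and polynomial iterates, Frantzikinakis~\cite{Fr1} showed that the correlation sequence can be approximated by nilsequences in quadratic mean; see~\cite{FH} for several variables. He asked whether the error can be taken to be null (\cite[Problem 20]{Fr2}; see~\cite{KLMR} and~\cite{DFKS} for the polynomial form, and~\cite{Ku} for a survey of the area). A positive answer is known under ergodicity assumptions~\cite{DFKS}, for pairwise independent polynomials (Frantzikinakis and Kuca~\cite{FK}; see also the recent work~\cite{FS}), and for linear iterates (Leng~\cite{Leng}). None of these results covers, for example,
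$$
\int f_0(x)f_1(T_1^nx)f_2(T_2^nx)f_3(T_3^{n^2}x)\,d\mu(x)
$$
in a general system. To our knowledge the general commuting case has remained open. Less is known for nilpotent groups, where much of the abelian theory is expected to persist~\cite{KKS}. We prove:

\begin{theorem}
\label{th:main}
Let $T_1,\dots,T_\ell$ be invertible measure preserving transformations of a probability space $(X,\mu)$ that generate a nilpotent group. Let $p_{i,j}\colon\Z^r\to\Z$ be polynomials and let $f_0,\dots,f_k\in L^\infty(\mu)$. Then the sequence
\begin{equation}
\label{eq:corr}
c(n)=\int f_0(x)\prod_{i=1}^k
f_i\bigl(T_1^{p_{i,1}(n)}\cdots T_\ell^{p_{i,\ell}(n)}x\bigr)\,d\mu(x)
\end{equation}
can be written in a unique way as $c=\phi+e$, where $\phi$ is a nilsequence and $e$ is null. The step of $\phi$ is bounded in terms of $k$, the largest degree of the polynomials, and the nilpotency class of the group.
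\end{theorem}

Nilpotent cannot be replaced by solvable, for the same reason as in the convergence problem (see~\cite{BL}). Let $T$ be the Bernoulli shift on $\{\pm1\}^\Z$ with the uniform measure, let $R$ be multiplication by a fixed $\xi\in\{\pm1\}^\Z$, and let $T'=RTR$. Then $T$ and $T'$ generate a metabelian group, and $\int (T^nx)_0(T'^nx)_0\,d\mu(x)=\xi_0\xi_n$ is essentially an arbitrary sequence of signs.

\subsection{A criterion for sequences in Hilbert space}
Theorem~\ref{th:main} is proved by induction, and the inductive step has nothing to do with groups. It involves the uniformity seminorms $\norm\cdot_{\LL,d}$ attached to an invariant mean $\LL$ on $\Z^r$, which are defined in Section~\ref{sec:seminorms}. By convention, $0$-step nilsequences are constants.

\begin{definition}
\label{def:structured}
Let $d\geq0$ be an integer. A sequence $c$ is \emph{$d$-structured} if it is the sum of a $d$-step nilsequence and a null sequence, and if
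$$
|\LL(ac)|\leq\norm a_{\LL,d+1}
$$
for every bounded sequence $a$ and every invariant mean $\LL$.
\end{definition}

\begin{theorem}
\label{th:criterion}
Let $(v(n)\colon n\in\Z^r)$ be a sequence in the unit ball of a Hilbert space $\CH$, and for $m\in\Z^r$ set
$$
u_m(n)=\langle v(n),v(n+m)\rangle\ .
$$
Assume that every sequence in the closure of $\{u_m\colon m\in\Z^r\}$ under pointwise convergence is $d$-structured. Then for every $f$ in the unit ball of $\CH$, the sequence $(\langle v(n),f\rangle)$ is $(d+1)$-structured.
\end{theorem}

The plan of the proof comes from the work of Host, Kra and Maass~\cite{HKM}. They turn a measurable isomorphism with an inverse limit of nilsystems into a topological one by using dual functions. These averages are continuous even when the functions they are built from are merely measurable, and there are enough of them to determine the system. We face the same kind of gap. Approximation in quadratic mean says that $c$ is described by a \emph{measurable} function on an inverse limit of nilsystems, and Theorem~\ref{th:main} says that this function is \emph{continuous}. We attach dual functions to the sequence $v$, prove continuity when $f$ is one of them, and show that every $f$ orthogonal to all of them gives a null sequence.

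Several other ideas are borrowed. The inequality in Definition~\ref{def:structured} is the anti-uniformity of~\cite{Fr1}. Replacing one function of an average by a weak limit of averages is a device used in~\cite{Fr3}. The change of variables that makes our dual functions simpler than $v$ is the one behind the reducible functions of Walsh~\cite{W}, although his convergence theorem is not used. The fact that an integral of nilsequences is a nilsequence up to a null sequence is due to Leibman~\cite{L15}. The new point is that, by compactness, the correlation with a dual function is exactly such an integral, and so no description of characteristic factors for~\eqref{eq:corr} is needed.

\subsection{Primes, integer parts and return times}
A null sequence can be arbitrary on the primes. This does not happen here:

\begin{theorem}
\label{th:primes}
If $r=1$, the null sequence in Theorem~\ref{th:main} satisfies
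\begin{equation}
\label{eq:nullprimes}
\frac1{\pi(N)}\sum_{p\leq N,\ p\text{ prime}}|e(p)|\to0\ ,
\end{equation}
where $\pi(N)$ is the number of primes up to $N$.
\end{theorem}

For a single transformation this was proved by Le~\cite{Le}; see also Tao and Ter\"av\"ainen~\cite{TT}.

For integer parts of real polynomials, decompositions with a small error were obtained in~\cite{Ko} and~\cite{KLMR}. In the second of these articles it is observed that an exact decomposition requires discontinuous functions, and it is asked whether Riemann integrable ones suffice. We show that indicator functions of boxes are all that has to be added.

\begin{corollary}
\label{cor:integer}
Let $T_1,\dots,T_\ell$ commute, let $p_{i,j}\colon\Z^r\to\R$ be polynomials, and define $c$ by~\eqref{eq:corr} with $\lfloor p_{i,j}(n)\rfloor$ in place of $p_{i,j}(n)$. For $\eta\in\{0,1\}^{k\times\ell}$, let
$$
B_\eta=\bigl\{n\colon \eta_{i,j}/2\leq\{p_{i,j}(n)\}<(\eta_{i,j}+1)/2
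\text{ for all }i,j\bigr\}\ .
$$
Then $c=\sum_\eta\one_{B_\eta}\phi_\eta+e$, where the $\phi_\eta$ are nilsequences and $e$ is null. If $r=1$, then $e$ can be chosen to satisfy~\eqref{eq:nullprimes}.
\end{corollary}

The last application uses the value of $\phi$ at a single point, which has no meaning for an approximation in quadratic mean. A \emph{Nil-Bohr$_0$ set} is a set containing $\{n\colon S^nz\in U\}$ for some nilsystem $(Z,S)$, point $z\in Z$ and neighborhood $U$ of $z$.

\begin{corollary}
\label{cor:return}
In Theorem~\ref{th:main}, assume that the $p_{i,j}$ have integer coefficients and zero constant term, and that $f_0=\dots=f_k=\one_A$ with $\mu(A)>0$. Then there exist $\delta>0$ and a Nil-Bohr$_0$ set $B$ such that $c(n)>\delta$ for all $n\in B$ outside a set of upper Banach density zero.
\end{corollary}

For arithmetic progressions and one transformation, a statement of this type is in~\cite{HSY}.

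We do not determine the best step in Theorem~\ref{th:main}. Nor do we treat arbitrary generalized polynomials, for which convergence of the averages was recently proved by Liu~\cite{Liu}.

\subsection{Guide to the paper}
Section~\ref{sec:background} collects the facts on nilsystems and seminorms that we use. Continuity is established in Section~\ref{sec:integrals} for integrals of nilsequences, and in Section~\ref{sec:dual} we reduce Theorem~\ref{th:criterion} to that case. Groups enter only in Section~\ref{sec:families}, where Theorem~\ref{th:main} is deduced. The applications are proved in Section~\ref{sec:applications}.

\section{Background}
\label{sec:background}

\subsection{Means and null sequences}
Sequences are bounded, complex valued and indexed by $\Z^r$. We write
$$
\sigma^ma(n)=a(n+m)\quad\text{and}\quad\Delta_ma=a\cdot\sigma^m\overline a\ .
$$
The closed unit disk is denoted by $\D$, and $\D^{\Z^r}$ carries the topology of pointwise convergence, which is compact and metrizable. The average over a finite set $\Phi$ is written $\E_{n\in\Phi}$, and $[N]=\{1,\dots,N\}$. Inner products are linear in the first variable.

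We say that $a$ \emph{has a mean}, written $\M(a)$ or $\M_n(a(n))$, if its averages along every F\o lner sequence converge to this number. In this case the averages on translates of $[H]^r$ converge uniformly, and so
\begin{equation}
\label{eq:fejer}
\E_{h,h'\in[H]^r}\,a(h'-h)\to\M(a)\quad\text{as }H\to\infty\ .
\end{equation}

An \emph{invariant mean} is a positive, translation invariant linear form $\LL$ on $\ell^\infty(\Z^r)$ with $\LL(1)=1$. Every limit point of the averages of a sequence along a F\o lner sequence is the value of some invariant mean. Thus if $\LL(|e|^2)=0$ for every $\LL$, then $e$ is null.

\subsection{Nilsystems and nilsequences}
A \emph{$d$-step nilsystem} is the quotient of a $d$-step nilpotent Lie group by a discrete cocompact subgroup, with an action of $\Z^r$ by left translations. Such a system is distal, and each closed orbit in it is a minimal, uniquely ergodic $d$-step nilsystem (see~\cite{AGH} and~\cite{L05}).

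Borrowing a term from~\cite{HKM}, we call the inverse limit of a sequence of minimal $d$-step nilsystems a \emph{system of order $d$}. A system $(Z,S)$ of order $d$ is compact metric, minimal and distal. It has a unique invariant probability measure $\mu_Z$, which has full support, and
$$
\M_n\bigl(F(S^nz)\bigr)=\int F\,d\mu_Z\quad\text{for all }F\in\CC(Z),\ z\in Z\ .
$$
In particular, the set of visits of a point to a nonempty open set has positive lower density.

Each closed orbit in a countable product of systems of order $d$ is a system of order $d$. It follows that the $d$-step nilsequences are exactly the sequences $(F(S^nz))$ with $(Z,S)$ of order $d$ and $F\in\CC(Z)$, and that countably many of them can always be written with the same $Z$ and the same $z$. They therefore form a uniformly closed algebra, stable under complex conjugation. A pointwise limit of translates of $(F(S^nz))$ has the form $(F(S^nz'))$, and so is again a $d$-step nilsequence.

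Let $\CN_d$ denote the set of sums $\phi+e$, where $\phi$ is a $d$-step nilsequence and $e$ is null.

\begin{lemma}
\label{lem:Nd}
The set $\CN_d$ is a uniformly closed algebra, stable under conjugation, and its elements have means. The decomposition $u=\phi+e$ of $u\in\CN_d$ is unique, and $\norm\phi_\infty\leq\norm u_\infty$.
\end{lemma}

\begin{proof}
If $|\phi(n)|>\norm u_\infty+\delta$ for some $n$ and some $\delta>0$, then this holds on a set of positive lower density. On that set $|e|>\delta$, a contradiction. This proves the inequality, and uniqueness follows. The inequality also shows that both components of a uniformly Cauchy sequence in $\CN_d$ are uniformly Cauchy. The remaining statements hold because the null sequences form a closed ideal of $\ell^\infty(\Z^r)$.
\end{proof}

We use the following classical consequence of distality.

\begin{proposition}
\label{prop:expectation}
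Let $p\colon Y\to Z$ be a topological factor map between systems of order $d$. For every $F\in\CC(Y)$, the conditional expectation of $F$ on $Z$ agrees almost everywhere with a continuous function.
\end{proposition}

\begin{proof}
A factor map between minimal distal systems has a relatively invariant measure (see~\cite{Gl}). This means that there is a positive linear map $E\colon\CC(Y)\to\CC(Z)$, commuting with the actions, such that $E1=1$ and $E(F\cdot\Psi\circ p)=\Psi\cdot EF$ for $\Psi\in\CC(Z)$. It is obtained by averaging successively over the fibers of the isometric extensions given by Furstenberg's structure theorem~\cite{Fu}. The form $F\mapsto\int EF\,d\mu_Z$ is an invariant probability measure on $Y$, and hence is $\mu_Y$. Thus $\int F\cdot\Psi\circ p\,d\mu_Y=\int EF\cdot\Psi\,d\mu_Z$ for all $\Psi$, and $EF$ is the conditional expectation.
\end{proof}

\subsection{Uniformity seminorms}
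\label{sec:seminorms}
Let $(\Omega,\rho,\sigma)$ be a measure preserving action of $\Z^r$. The seminorms of Host and Kra~\cite{HK1} are given, for $F\in L^\infty(\rho)$, by
$$
\nnorm F_1^2=\M_m\Bigl(\int F\cdot\overline F\circ\sigma^m\,d\rho\Bigr)\ ,\qquad
\nnorm F_{d+1}^{2^{d+1}}=\M_m\bigl(\nnorm{F\cdot\overline F\circ\sigma^m}_d^{2^d}\bigr)\ .
$$
These means exist, $|\int F\,d\rho|\leq\nnorm F_1$, and $\nnorm F_d^{2^d}$ is the integral of the same quantity over the ergodic components of $\rho$.

Now let $a$ be a sequence and $\LL$ an invariant mean. Let $\Omega$ be the pointwise closure of the set of translates of $a$, and define an invariant measure $\rho$ on $\Omega$ by
\begin{equation}
\label{eq:furstenberg}
\int F\,d\rho=\LL\bigl(n\mapsto F(\sigma^na)\bigr)\ ,\quad F\in\CC(\Omega)\ .
\end{equation}
Following~\cite{HK2}, we set $\norm a_{\LL,d}=\nnorm{F_0}_d$, where $F_0(\omega)=\omega(0)$. This quantity is unchanged when $a$ is replaced by $\overline a$, and
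\begin{equation}
\label{eq:recursion}
|\LL(a)|\leq\norm a_{\LL,1}\ ,\qquad
\norm a_{\LL,d+1}^{2^{d+1}}=\M_m\bigl(\norm{\Delta_ma}_{\LL,d}^{2^d}\bigr)\ .
\end{equation}

\begin{proposition}
\label{prop:inverse}
Let $d\geq1$. If $\M(a\overline\psi)=0$ for every $d$-step nilsequence $\psi$, then $\norm a_{\LL,d+1}=0$ for every invariant mean $\LL$.
\end{proposition}

Here it matters that the hypothesis concerns all F\o lner sequences. For $r=1$ this is the inverse theorem of~\cite{HK2}; see~\cite{FH} for several variables. The short deduction from the ergodic structure theorem is included in the Appendix.

\section{Integrals of nilsequences}
\label{sec:integrals}

\subsection{Projections}
Let $(Z,S)$ be a system of order $d$ and fix $z\in Z$. For $\Psi\in\CC(Z)$, write $\Psi_z(n)=\Psi(S^nz)$.

\begin{lemma}
\label{lem:projection}
For every $u\in\CN_d$ there exists a unique function $\Pi u\in\CC(Z)$ such that
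$$
\int\Pi u\cdot\Psi\,d\mu_Z=\M(u\Psi_z)\quad\text{for every }\Psi\in\CC(Z)\ .
$$
Moreover $\norm{\Pi u}_\infty\leq\norm u_\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Nd} we can assume that $u(n)=F(S^ny)$, where $Y$ is a system of order $d$, $y\in Y$ and $F\in\CC(Y)$. Replacing $Y$ by the closed orbit of $(y,z)$ in $Y\times Z$, we can assume that there is a factor map $Y\to Z$ taking $y$ to $z$. Let $\Pi u$ be the continuous version of the conditional expectation of $F$, given by Proposition~\ref{prop:expectation}. The formula follows from the unique ergodicity of $Y$. Uniqueness and the bound hold because $\mu_Z$ has full support.
\end{proof}

\subsection{From measurable to continuous}
The next result is a version of a theorem of Leibman~\cite{L15}. We give a direct proof, which keeps track of the step.

\begin{proposition}
\label{prop:integral}
Let $\CK$ be a compact subset of $\D^{\Z^r}$ contained in $\CN_d$, and let $\nu$ be a Borel probability measure on $\CK$. Then the sequence
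$c(n)=\int u(n)\,d\nu(u)$
belongs to $\CN_d$.
\end{proposition}

\begin{proof}
Suppose that $a$ is a sequence such that $ua$ has a mean for every $u\in\CK$. Then $u\mapsto\M(ua)$ is a pointwise limit of a sequence of continuous functions, and so is Borel. By dominated convergence along each F\o lner sequence, $ca$ has a mean and
\begin{equation}
\label{eq:exchange}
\M(ca)=\int\M(ua)\,d\nu(u)\ .
\end{equation}
By Lemma~\ref{lem:Nd}, this applies to every $a\in\CN_d$.

\subsubsection{} We first find a measurable function describing $c$. Endow the space of all $d$-step nilsequences with the inner product $\M(\phi\overline\psi)$. On this space we have $|\M(c\overline\psi)|\leq\M(|\psi|^2)^{1/2}$. By the Riesz Representation Theorem in its completion, there exists a sequence $(\phi_j)$ of $d$-step nilsequences, Cauchy for this inner product, such that
\begin{equation}
\label{eq:riesz}
\M(c\overline\psi)=\lim_{j\to\infty}\M(\phi_j\overline\psi)
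\quad\text{for every $d$-step nilsequence }\psi\ .
\end{equation}
Choose a system $(Z,S)$ of order $d$, a point $z$ and functions $F_j\in\CC(Z)$ with $\phi_j(n)=F_j(S^nz)$ for all $j$. Then $F_j$ converges in $L^2(\mu_Z)$ to some function $F$, and
\begin{equation}
\label{eq:F}
\int F\Psi\,d\mu_Z=\M(c\Psi_z)\quad\text{for every }\Psi\in\CC(Z)\ .
\end{equation}

\subsubsection{} We show that $F$ has a continuous version. Let $\Pi$ be associated to $Z$ and $z$ by Lemma~\ref{lem:projection}. Given $y\in Z$, choose nonnegative continuous functions $\Psi^{(j)}$ of integral $1$ whose supports shrink to $y$. Then $\Pi u(y)=\lim_j\M(u\Psi^{(j)}_z)$, and so $\Pi u(y)$ is a Borel function of $u\in\CK$. It is also continuous in $y$, and hence jointly Borel, and it is bounded by $1$. Set
$$
\widetilde F(y)=\int\Pi u(y)\,d\nu(u)\ .
$$
Since $Z$ is metrizable, dominated convergence shows that $\widetilde F$ is continuous. By Fubini's Theorem and~\eqref{eq:exchange},
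$$
\int\widetilde F\Psi\,d\mu_Z=\int\M(u\Psi_z)\,d\nu(u)=\M(c\Psi_z)\ .
$$
Comparing with~\eqref{eq:F}, we obtain $F=\widetilde F$ almost everywhere.

\subsubsection{} Let $\phi(n)=\widetilde F(S^nz)$ and $e=c-\phi$. It remains to check that $e$ is null. We have $\M(|\phi_j-\phi|^2)=\norm{F_j-F}_{L^2(\mu_Z)}^2\to0$. Thus by~\eqref{eq:riesz}, $\M(\psi\overline e)=0$ for every $d$-step nilsequence $\psi$, and therefore for every $\psi\in\CN_d$. In particular this holds for $\psi=\phi$ and for every $\psi\in\CK$. We can now apply~\eqref{eq:exchange} with $a=\overline e$, and it gives $\M(c\overline e)=0$. Hence $\M(|e|^2)=\M(c\overline e)-\M(\phi\overline e)=0$.
\end{proof}

\section{Dual functions}
\label{sec:dual}

Throughout this section, $v$, $u_m$ and $d$ are as in Theorem~\ref{th:criterion}, and $\CK$ is the closure of $\{u_m\colon m\in\Z^r\}$ in $\D^{\Z^r}$. For $f\in\CH$ we write
$$
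c_f(n)=\langle v(n),f\rangle\ .
$$
The map $f\mapsto c_f$ is conjugate linear and $\norm{c_f}_\infty\leq\norm f$.

\subsection{The seminorm estimate}

\begin{lemma}
\label{lem:vdc}
For every $f\in\CH$, every sequence $a$ and every invariant mean $\LL$, we have $|\LL(ac_f)|\leq\norm f\,\norm a_{\LL,d+2}$.
\end{lemma}

\begin{proof}
Assume that $\norm f=1$ and set $x(n)=a(n)v(n)$. By invariance, $\LL(ac_f)$ is the value of $\LL$ on the sequence $\langle\E_{h\in[H]^r}x(n+h),f\rangle$. By the Cauchy--Schwarz Inequality and invariance again,
\begin{align*}
|\LL(ac_f)|^2
&\leq\LL\bigl(n\mapsto\norm{\E_{h\in[H]^r}x(n+h)}^2\bigr)\\
&=\E_{h,h'\in[H]^r}\,\LL\bigl(\Delta_{h'-h}a\cdot u_{h'-h}\bigr)\ .
\end{align*}
Since each $u_m$ is $d$-structured, this is at most
$$
\E_{h,h'\in[H]^r}\norm{\Delta_{h'-h}a}_{\LL,d+1}
\leq\Bigl(\E_{h,h'\in[H]^r}\norm{\Delta_{h'-h}a}_{\LL,d+1}^{2^{d+1}}\Bigr)^{1/2^{d+1}}\ .
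$$
By~\eqref{eq:fejer} and~\eqref{eq:recursion}, the right hand side tends to $\norm a_{\LL,d+2}^2$.
\end{proof}

\subsection{Dual functions of a sequence of vectors}

\begin{definition}
A \emph{dual function} of $v$ is an element $D\in\CH$ of the form
\begin{equation}
\label{eq:dual}
D=\lim_{j\to\infty}\E_{m\in\Phi_j}\,\overline{\psi(m)}\,v(m)\ ,
\end{equation}
where $\psi$ is a $(d+1)$-step nilsequence with $|\psi|\leq1$ and $(\Phi_j)$ is any F\o lner sequence along which the limit exists weakly.
\end{definition}

The next two lemmas say that dual functions have the desired regularity and that there are enough of them.

\begin{lemma}
\label{lem:dual}
If $D$ is a dual function of $v$, then $c_D\in\CN_{d+1}$.
\end{lemma}

\begin{proof}
Let $D$ be given by~\eqref{eq:dual}. For fixed $n$, the F\o lner property allows us to replace $m$ by $n+m$, and so
\begin{equation}
\label{eq:shift}
c_D(n)=\lim_{j}\E_{m\in\Phi_j}\psi(m)\langle v(n),v(m)\rangle
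=\lim_{j}\E_{m\in\Phi_j}(\sigma^m\psi\cdot u_m)(n)\ .
\end{equation}
Let $\CK'$ be the set of products $\psi'u$, where $\psi'$ lies in the pointwise closure of the translates of $\psi$ and $u\in\CK$. This is a compact subset of $\D^{\Z^r}$. Each $\psi'$ is a $(d+1)$-step nilsequence and $\CK\subset\CN_d$ by hypothesis, and so $\CK'\subset\CN_{d+1}$.

Let $\nu_j$ be the average over $m\in\Phi_j$ of the Dirac masses at the points $\sigma^m\psi\cdot u_m$ of $\CK'$, and let $\nu$ be a weak-$*$ limit point of $(\nu_j)$. Evaluation at $n$ is continuous on $\CK'$, and so~\eqref{eq:shift} gives
$$
c_D(n)=\int_{\CK'}u(n)\,d\nu(u)\quad\text{for every }n\in\Z^r\ .
$$
Proposition~\ref{prop:integral} now applies.
\end{proof}

\begin{lemma}
\label{lem:orthogonal}
If $f$ is orthogonal to every dual function of $v$, then $c_f$ is null.
\end{lemma}

\begin{proof}
Let $\psi$ be a $(d+1)$-step nilsequence with $|\psi|\leq1$. The unit ball of $\CH$ is weakly sequentially compact, and so every F\o lner sequence has a subsequence along which the limit~\eqref{eq:dual} exists. Along this subsequence, the averages of $c_f\overline\psi$ tend to $\langle D,f\rangle=0$. Thus $\M(c_f\overline\psi)=0$.

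By Proposition~\ref{prop:inverse}, $\norm{c_f}_{\LL,d+2}=0$ for every invariant mean $\LL$. Lemma~\ref{lem:vdc} with $a=\overline{c_f}$ then gives $\LL(|c_f|^2)=0$ for every $\LL$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:criterion}}
Write $f=f'+f''$, where $f'$ belongs to the closed linear span of the dual functions and $f''$ is orthogonal to it. By Lemma~\ref{lem:dual}, $c_{f'}$ is a uniform limit of elements of $\CN_{d+1}$, and so belongs to $\CN_{d+1}$ by Lemma~\ref{lem:Nd}. By Lemma~\ref{lem:orthogonal}, $c_{f''}$ is null. Hence $c_f\in\CN_{d+1}$. The inequality required in Definition~\ref{def:structured} is Lemma~\ref{lem:vdc}.
\qed

\section{Polynomial families}
\label{sec:families}

To iterate Theorem~\ref{th:criterion} we use the PET induction of Bergelson~\cite{Be}, as adapted to nilpotent groups by Leibman~\cite{L98}. Because the hypothesis of the theorem involves limits of the sequences $u_m$, we treat all values of $m$ at once by enlarging the group.

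\subsection{Definitions}
\label{sec:defpoly}
Let $G$ be a countable group. Maps from $\Z^r$ to $G$ form a group under pointwise multiplication, with unit $1$. For such a map $g$, write $\partial_mg(n)=g(n)\inv g(n+m)$.

\begin{definition}
A \emph{polynomial family of height $s$} in $G$ is a finite nonempty set $\CG$ of maps from $\Z^r$ to $G$, together with groups of such maps
$$
P_0\supset P_1\supset\dots\supset P_{s+1}=\{1\}\ ,
$$
such that $\CG\subset P_0$ and $\partial_mg\in P_{t+1}$ whenever $0\leq t\leq s$, $g\in P_t$ and $m\in\Z^r$.
\end{definition}

Each $P_t$ is invariant under translations, since $\sigma^mg=g\cdot\partial_mg$. Countability of $G$ is no restriction: we can replace any group by the subgroup generated by the values of the members of $\CG$, and $P_t$ by the group of its elements with values in this subgroup.

The main example is the following. Let $G$ be nilpotent of class $\kappa$ and let $q\geq1$. Let $G_0=G$ and, for $i\geq1$, let $G_i$ be the term of index $\lceil i/q\rceil$ of the lower central series. Then $[G_i,G_j]\subset G_{i+j}$, $G_q=G$ and $G_{q\kappa+1}$ is trivial. Let $P_t$ be the set of maps $g$ such that $\partial_{m_1}\cdots\partial_{m_j}g$ takes its values in $G_{t+j}$ for all $j\geq0$ and all $m_1,\dots,m_j$. By the theorem of Lazard and Leibman (\cite{L02}; see also~\cite[Section 2]{ZK}), each $P_t$ is a group. If $T\in G$ and $p\colon\Z^r\to\Z$ is a polynomial of degree at most $q$, then $n\mapsto T^{p(n)}$ belongs to $P_0$. Therefore every finite nonempty set of products of such maps is a polynomial family of height $q\kappa$.

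\subsection{The set of correlations of a family}
Actions of $G$ on probability spaces are taken to be measure preserving right actions, and we write $(\gamma f)(x)=f(x\gamma)$ for $\gamma\in G$. Let $\Cor(\CG)$ be the set of all sequences
\begin{equation}
\label{eq:CorG}
c(n)=\int\prod_{g\in\CG}g(n)f_g\,d\mu\ ,
\end{equation}
as the action ranges over all actions of $G$ and the $f_g$ over all measurable functions with values in $\D$. By invariance of the measure,
\begin{equation}
\label{eq:left}
\Cor(h\CG)=\Cor(\CG)\quad\text{for every }h\in P_0\ .
\end{equation}

\begin{lemma}
\label{lem:compact}
The set $\Cor(\CG)$ is compact in $\D^{\Z^r}$.
\end{lemma}

\begin{proof}
Let $G$ act on the compact metrizable space $\Omega=\D^{\CG\times G}$ by $(\omega\beta)(g,\gamma)=\omega(g,\beta\gamma)$. To an invariant probability measure $\rho$ on $\Omega$ we associate the sequence
$$
n\mapsto\int\prod_{g\in\CG}\omega\bigl(g,g(n)\bigr)\,d\rho(\omega)\ ,
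$$
which belongs to $\Cor(\CG)$. This defines a continuous map on the weak-$*$ compact set of invariant probability measures. The map is onto: the sequence~\eqref{eq:CorG} is obtained from the image of $\mu$ under the equivariant map $x\mapsto(f_g(x\gamma)\colon g\in\CG,\ \gamma\in G)$.
\end{proof}

\subsection{The derived family}
Assume that $1\in\CG$ and that $\CG'=\CG\setminus\{1\}$ is not empty. For $g\in\CG'$, define two maps from $\Z^r$ to the product group $G^{\Z^r}$ by
$$
\hat g(n)=\bigl(g(n)\colon m\in\Z^r\bigr)\ ,\qquad
\check g(n)=\bigl(g(n+m)\colon m\in\Z^r\bigr)\ .
$$
Let $G^*$ be the countable group generated by the values of these maps, and let $P_t^*$ be the group of maps from $\Z^r$ to $G^*$ all of whose coordinates belong to $P_t$. With these groups,
$$
\CG^*=\{\hat g\colon g\in\CG'\}\cup\{\check g\colon g\in\CG'\}
$$
is a polynomial family of height $s$ in $G^*$. We call it the \emph{derived family}.

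\begin{lemma}
\label{lem:derived}
Every $c\in\Cor(\CG)$ can be written $c(n)=\langle v(n),f\rangle$, with $f$ and all $v(n)$ in the unit ball of a Hilbert space, in such a way that for every $m$ the sequence $u_m(n)=\langle v(n),v(n+m)\rangle$ belongs to $\Cor(\CG^*)$.
\end{lemma}

\begin{proof}
Let $c$ be given by~\eqref{eq:CorG}. In $L^2(\mu)$, take $v(n)=\prod_{g\in\CG'}g(n)f_g$, and let $f$ be the conjugate of the function attached to $1\in\CG$. Then
$$
u_m(n)=\int\prod_{g\in\CG'}g(n)f_g\cdot\prod_{g\in\CG'}g(n+m)\overline{f_g}\,d\mu\ .
$$
Let $G^*$ act on $X$ through its coordinate of index $m$. Attach $f_g$ to $\hat g$ and $\overline{f_g}$ to $\check g$, multiplying the functions when two of these maps coincide. The resulting element of $\Cor(\CG^*)$ is $u_m$.
\end{proof}

\subsection{Weights}
Let $\CG$ be a polynomial family of height $s$. For $g\in\CG$ and $0\leq t\leq s$, let $w_t(\CG,g)$ be the number of left cosets of $P_{t+1}$ that meet $\CG\cap gP_t$. The \emph{weight} of $\CG$ is the smallest of the vectors
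$$
\bigl(w_0(\CG,g),\dots,w_s(\CG,g)\bigr)\ ,\quad g\in\CG\ ,
$$
for the lexicographic order, which is a well ordering of $\N^{s+1}$.

If $\CG$ has at least two members, choose $g_0\in\CG$ at which the minimum is attained. We call $(g_0\inv\CG)^*$ a \emph{reduction} of $\CG$.

\begin{lemma}
\label{lem:PET}
A reduction of $\CG$ has smaller weight than $\CG$. Successive reductions lead to a family with one member, after a number of steps bounded in terms of $s$ and $|\CG|$.
\end{lemma}

\begin{proof}
Left multiplication by $g_0\inv$ permutes the left cosets of each $P_t$, and so we can assume that $g_0=1$. Let $\tau\leq s$ be the largest integer such that $\CG'$ meets $P_\tau$, and choose $h\in\CG'\cap P_\tau$.

Let $t\leq\tau$, so that $\hat hP_t^*=P_t^*$. For $g\in\CG'$, the three conditions $g\in P_t$, $\hat g\in P_t^*$ and $\check g\in P_t^*$ are equivalent. When they hold, $\hat g$ and $\check g$ lie in the same left coset of $P_{t+1}^*$, because the coordinates of $\hat g\inv\check g$ are the maps $\partial_mg$. Moreover, $\hat g_1$ and $\hat g_2$ lie in the same left coset of $P_{t+1}^*$ if and only if $g_1$ and $g_2$ lie in the same left coset of $P_{t+1}$. Thus $w_t(\CG^*,\hat h)$ is the number of left cosets of $P_{t+1}$ that meet $\CG'\cap P_t$.

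For $t<\tau$ this number is $w_t(\CG,1)$, since the coset of $1$ contains $h$. For $t=\tau$ it is $w_\tau(\CG,1)-1$, since $\CG'$ does not meet $P_{\tau+1}$. This proves the first statement.

For the second, fix $s$. We show by induction on $w\in\N^{s+1}$ that for every $K$, the number of steps is bounded on the families of weight $w$ with at most $K$ members. The reductions of such families have at most $2K$ members. Their weights are smaller than $w$ and have entries at most $2K$, and so take only finitely many values. The induction hypothesis applies to each of these values.
\end{proof}

\subsection{Conclusion of the proof}

\begin{theorem}
\label{th:families}
If $d$ successive reductions lead from the polynomial family $\CG$ to a family with one member, then every sequence in $\Cor(\CG)$ is $d$-structured.
\end{theorem}

\begin{proof}
If $d=0$, the sequences in $\Cor(\CG)$ are constants of modulus at most $1$, and they are $0$-structured by~\eqref{eq:recursion}. Let $d\geq1$. By~\eqref{eq:left} we can assume that $1\in\CG$ and that the first reduction is $\CG^*$. Write $c\in\Cor(\CG)$ as in Lemma~\ref{lem:derived}. By Lemma~\ref{lem:compact}, the pointwise closure of $\{u_m\}$ is contained in $\Cor(\CG^*)$, whose elements are $(d-1)$-structured by induction. By Theorem~\ref{th:criterion}, $c$ is $d$-structured.
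\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We can assume that $|f_i|\leq1$ for all $i$. The group generated by $T_1,\dots,T_\ell$ acts on the right by $x\gamma=\gamma\inv x$. The sequence~\eqref{eq:corr} then belongs to $\Cor(\CG)$, where $\CG$ consists of $1$ and the maps
$$
n\mapsto T_\ell^{-p_{i,\ell}(n)}\cdots T_1^{-p_{i,1}(n)}\ ,\quad1\leq i\leq k\ .
$$
By Section~\ref{sec:defpoly}, this is a polynomial family whose height is bounded in terms of the degrees and the nilpotency class. The decomposition and the bound on the step follow from Theorem~\ref{th:families} and Lemma~\ref{lem:PET}, and uniqueness from Lemma~\ref{lem:Nd}.
\end{proof}

In particular cases, a direct use of Theorem~\ref{th:criterion} gives a better step. For commuting $T_1,\dots,T_k$ and $v(n)=\prod_{i=1}^kf_i\circ T_i^n$, the sequences $u_m$ are linear correlations of the $k-1$ commuting transformations $T_iT_k\inv$. By Lemma~\ref{lem:compact}, their limits are also linear correlations of $k-1$ commuting transformations. Induction on $k$ recovers the theorem of Leng~\cite{Leng}, with a $k$-step nilsequence.

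\section{Using the decomposition}
\label{sec:applications}

\subsection{The primes}
Here $r=1$. We prove Theorem~\ref{th:primes} for the correlations of any polynomial family, by the comparison method of~\cite{FHK}.

Let $\CA$ be the linear span of the sets $\Cor(\CG)$, over all polynomial families $\CG$, and let $\overline\CA$ be its uniform closure. By taking products of groups and of actions, we see that $\CA$ is an algebra, and it is stable under conjugation. The next statement is essentially in~\cite{Fr1}; it can also be read off from the dual functions of~\cite{HKM}.

\begin{lemma}
\label{lem:nilinA}
Every nilsequence belongs to $\overline\CA$.
\end{lemma}

\begin{proof}
Let $(Z,S)$ be a system of order $k-1$, with $k\geq2$, and let $z\in Z$. Let $\epsilon$ range over the nonempty subsets of $[k]$, and write $h\cdot\epsilon=\sum_{j\in\epsilon}h_j$. It is shown in~\cite[Section 5 and Appendix A]{HKM} that the averages
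$\E_{h\in[N]^k}\prod_\epsilon F_\epsilon\circ S^{h\cdot\epsilon}$
converge uniformly when the $F_\epsilon$ are continuous. Writing $\CD_kF$ for the limit when all $F_\epsilon$ equal $F$, it is also shown there that the functions $\CD_kF$ generate a dense subalgebra of $\CC(Z)$. It thus suffices to check that $(\CD_kF(S^nz))$ belongs to $\CA$.

The limits at $z$ define a probability measure $\lambda$ on $Z^{2^k-1}$. It is invariant under the commuting maps $S_1,\dots,S_k$, where $S_j$ applies $S$ to the coordinates $y_\epsilon$ with $j\in\epsilon$ and fixes the others. Setting $H_j(y)=\prod_{\min\epsilon=j}F(y_\epsilon)$, we have
$$
\CD_kF(S^nz)=\int\prod_\epsilon F(S^ny_\epsilon)\,d\lambda(y)
=\int\prod_{j=1}^kH_j(S_j^ny)\,d\lambda(y)\ ,
$$
and this sequence belongs to $\CA$.
\end{proof}

For $a\colon\Z\to\C$ supported in $[N]$, we normalize the Gowers norms by
$$
|a|_{N,1}=\Bigl|\frac1N\sum_na(n)\Bigr|\ ,\qquad
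|a|_{N,k+1}^{2^{k+1}}=\frac1N\sum_{h\in\Z}|\Delta_ha|_{N,k}^{2^k}\ .
$$

\begin{lemma}
\label{lem:gowers}
Let $\CG$ and $d$ be as in Theorem~\ref{th:families} and let $c\in\Cor(\CG)$. For all integers $W,b$ and every $a$ supported in $[N]$,
$$
\bigl|\E_{n\in[N]}\,a(n)c(Wn+b)\bigr|\leq2\,|a|_{N,d+1}\ .
$$
\end{lemma}

\begin{proof}
This is clear for $d=0$. For $d\geq1$, normalize $\CG$ as before and write $c$ as in Lemma~\ref{lem:derived}. The square of the left hand side is at most
$$
\bigl\Vert\E_{n\in[N]}\,a(n)v(Wn+b)\bigr\Vert^2
=\frac1N\sum_{|h|<N}\E_{n\in[N]}\,\Delta_ha(n)\,u_{Wh}(Wn+b)\ .
$$
By induction this is at most $\frac2N\sum_{|h|<N}|\Delta_ha|_{N,d}$, which is at most $4\,|a|_{N,d+1}^2$ by the H\"older Inequality.
\end{proof}

Let $\Lambda'(n)$ be $\log n$ if $n$ is prime and $0$ otherwise. Let $W$ be the product of the primes less than $w$, let $R_W$ be the set of $b\in[W]$ coprime to $W$, and set
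$$
\Lambda'_{w,b}(n)=\frac{|R_W|}W\,\Lambda'(Wn+b)\ .
$$
The theorem of Green, Tao and Ziegler (\cite{GT1}, \cite{GT2}, \cite{GTZ}; see~\cite[Theorem 2.2]{FHK} for this form, up to a normalizing constant) states that for every $k\geq1$,
\begin{equation}
\label{eq:GTZ}
\lim_{w\to\infty}\limsup_{N\to\infty}\max_{b\in R_W}
\bigl|(\Lambda'_{w,b}-1)\one_{[N]}\bigr|_{N,k}=0\ .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:primes}]
By Lemma~\ref{lem:gowers} and~\eqref{eq:GTZ}, every $u\in\CA$ satisfies
\begin{equation}
\label{eq:compare}
\lim_{w\to\infty}\limsup_{N\to\infty}\max_{b\in R_W}
\bigl|\E_{n\in[N]}(\Lambda'_{w,b}(n)-1)\,u(Wn+b)\bigr|=0\ .
\end{equation}
By the prime number theorem in progressions, $\E_{n\in[N]}\Lambda'_{w,b}(n)\to1$ for $b\in R_W$. Hence~\eqref{eq:compare} extends to $u\in\overline\CA$.

Let $c\in\Cor(\CG)$ and let $c=\phi+e$ be its decomposition. By Lemma~\ref{lem:nilinA}, the sequence $u=|e|^2=|c-\phi|^2$ belongs to $\overline\CA$. Since $u$ is null, $\E_{n\in[N]}u(Wn+b)\to0$ for fixed $W$ and $b$. Splitting into residue classes modulo $W$, we obtain for every $w$
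\begin{multline*}
\limsup_{N\to\infty}\E_{n\in[N]}\Lambda'(n)u(n)\\
\leq\limsup_{N\to\infty}\max_{b\in R_W}
\bigl|\E_{n\in[N]}(\Lambda'_{w,b}(n)-1)\,u(Wn+b)\bigr|\ .
\end{multline*}
By~\eqref{eq:compare}, the left hand side is $0$. For a bounded sequence, the average over the primes up to $N$ and the average over $[N]$ with weight $\Lambda'$ differ by a quantity tending to $0$ (see~\cite[Lemma 2.1]{FHK}). Thus the averages of $|e|^2$ over the primes tend to $0$, and~\eqref{eq:nullprimes} follows.
\end{proof}

\subsection{Integer parts}

\begin{proof}[Proof of Corollary~\ref{cor:integer}]
As in~\cite{Ko}, we pass to a suspension. The group $\R^{k\times\ell}$ acts on $X\times[0,1)^{k\times\ell}$ by
$$
(x,y)\cdot t=\Bigl(\prod_{i,j}T_j^{\lfloor y_{i,j}+t_{i,j}\rfloor}x,\
\bigl(\{y_{i,j}+t_{i,j}\}\bigr)_{i,j}\Bigr)\ ,
$$
preserving the product of $\mu$ and Lebesgue measure. Fix $\eta$. Let $g_0=0$ and, for $1\leq i\leq k$, let $g_i(n)$ be the matrix with entries $p_{i,j}(n)-\eta_{i,j}/2$ in row $i$ and zeros elsewhere. These maps form a polynomial family: if $s$ is the largest degree, take for $P_t$ the polynomial maps of degree at most $s-t$.

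Attach the function $2^{k\ell}f_0(x)\one_{[0,1/2)^{k\times\ell}}(y)$ to $g_0$ and the function $f_i(x)$ to $g_i$, and let $c_\eta$ be the resulting correlation sequence. By Theorem~\ref{th:families} and Lemma~\ref{lem:PET}, $c_\eta=\phi_\eta+e_\eta$ with $\phi_\eta$ a nilsequence and $e_\eta$ null. If $r=1$, then $e_\eta$ satisfies~\eqref{eq:nullprimes} by the preceding proof.

For $n\in B_\eta$ and $0\leq y_{i,j}<1/2$, we have
$$
\lfloor y_{i,j}+p_{i,j}(n)-\eta_{i,j}/2\rfloor=\lfloor p_{i,j}(n)\rfloor\ .
$$
Thus $c=c_\eta$ on $B_\eta$. Since the sets $B_\eta$ partition $\Z^r$, we can take $e=\sum_\eta\one_{B_\eta}e_\eta$.
\end{proof}

\subsection{Return times}
For a sequence $(n_j\colon j\geq1)$ in $\Z^r$ and a finite set $\alpha\subset\N$, write $n_\alpha=\sum_{j\in\alpha}n_j$. We use the IP polynomial Szemer\'edi Theorem, due to Bergelson and McCutcheon~\cite{BM} for commuting transformations and to Zorin-Kranich~\cite{ZK} for nilpotent groups. Under the hypotheses of Corollary~\ref{cor:return}, it states that for every sequence $(n_j)$, the numbers $c(n_\alpha)$ have a positive IP-limit along some IP-ring. In particular, $c(n_\alpha)$ does not tend to $0$ as $\min\alpha\to\infty$.

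\begin{proof}[Proof of Corollary~\ref{cor:return}]
Write $c(n)=F(S^nz)+e(n)$, where $(Z,S)$ is a system of order $d$, $F\in\CC(Z)$ and $e$ is null. We claim that $F(z)\neq0$.

Suppose otherwise. Then $U_j=\{|F|<1/j\}$ is an open neighborhood of $z$ for every $j\geq1$. We construct $(n_j)$ such that, for every nonempty finite $\alpha$,
$$
S^{n_\alpha}z\in U_{\min\alpha}\quad\text{and}\quad|e(n_\alpha)|<1/\max\alpha\ .
$$
Assume that $n_1,\dots,n_{j-1}$ have been chosen. The intersection of $U_j$ with the sets $S^{-n_\alpha}U_{\min\alpha}$, $\emptyset\neq\alpha\subset[j-1]$, is an open neighborhood of $z$. The set of $n$ such that $S^nz$ lies in it has positive lower density. The set of $n$ such that $|e(n+n_\alpha)|\geq1/j$ for some $\alpha\subset[j-1]$, possibly empty, has density zero. Take $n_j$ in the first set and outside the second. The resulting sequence satisfies $c(n_\alpha)<2/\min\alpha$, contradicting the theorem just quoted. This proves the claim.

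Let $\delta=|F(z)|/3$ and $B=\{n\colon|F(S^nz)|>2\delta\}$. Every neighborhood of $z$ contains one that is lifted from a nilsystem, and so $B$ is a Nil-Bohr$_0$ set. If $n\in B$ and $|e(n)|\leq\delta$, then $c(n)=|c(n)|>\delta$. Finally, the set $\{n\colon|e(n)|>\delta\}$ has upper Banach density zero.
\end{proof}

\appendix
\section{The inverse theorem for bounded sequences}

We prove Proposition~\ref{prop:inverse} by the argument of~\cite{HK2}. It rests on the ergodic structure theorem, proved in~\cite{HK1} for $r=1$ and in~\cite{Gr} and~\cite{CS} in general, in the following form. If $(\Omega,\rho',\sigma)$ is an ergodic action of $\Z^r$ and $\nnorm F_{d+1}>0$, then $F$ has nonzero conditional expectation on some measure theoretic factor that is a $d$-step nilsystem.

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Assume that $\norm a_{\LL,d+1}>0$, and let $\Omega$, $\rho$ and $F_0$ be as in Section~\ref{sec:seminorms}. For some ergodic component $\rho'$ of the measure~\eqref{eq:furstenberg}, we have $\nnorm{F_0}_{d+1}>0$. Hence there exist a $d$-step nilsystem $(Z,S)$, a measure theoretic factor map $\theta$ from $(\Omega,\rho')$ to $Z$, and $\Psi\in\CC(Z)$ such that
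$$
\delta=\int F_0\cdot\overline\Psi\circ\theta\,d\rho'\neq0\ .
$$
By the pointwise ergodic theorem there exists $\omega\in\Omega$ such that, with $y=\theta(\omega)$,
$$
\E_{n\in[N]^r}\,\omega(n)\overline{\Psi(S^ny)}\to\delta\ .
$$

Choose a net $(t_i)$ in $\Z^r$ such that $\sigma^{t_i}a\to\omega$ and such that the maps $S^{t_i}$ converge pointwise on $Z$. Since $Z$ is distal, its enveloping semigroup is a group (see~\cite{Aus}), and so the limit map is onto. Thus there exists $z\in Z$ with $S^{t_i}z\to y$. Let $\psi(n)=\Psi(S^nz)$. For every $n$,
$$
a(n+t_i)\overline{\psi(n+t_i)}\to\omega(n)\overline{\Psi(S^ny)}\ .
$$
Therefore, for each $N$ we can choose a translate $\Phi_N$ of $[N]^r$ in such a way that the averages of $a\overline\psi$ on $\Phi_N$ tend to $\delta$. Since $(\Phi_N)$ is a F\o lner sequence, this contradicts $\M(a\overline\psi)=0$.
\end{proof}

\begin{thebibliography}{99}

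\bibitem{Aus} J.~Auslander. \emph{Minimal flows and their extensions}. North-Holland Math. Studies 153, 1988.

\bibitem{AGH} L.~Auslander, L.~Green and F.~Hahn. \emph{Flows on homogeneous spaces}. Ann. of Math. Studies 53, 1963.

\bibitem{Be} V.~Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam. Systems} 7 (1987), 337--349.

\bibitem{BHK} V.~Bergelson, B.~Host and B.~Kra, with an appendix by I.~Ruzsa. Multiple recurrence and nilsequences. \emph{Invent. Math.} 160 (2005), 261--303.

\bibitem{BL} V.~Bergelson and A.~Leibman. A nilpotent Roth theorem. \emph{Invent. Math.} 147 (2002), 429--470.

\bibitem{BM} V.~Bergelson and R.~McCutcheon. An ergodic IP polynomial Szemer\'edi theorem. \emph{Mem. Amer. Math. Soc.} 146 (2000).

\bibitem{CS} P.~Candela and B.~Szegedy. Nilspace factors for general uniformity seminorms, cubic exchangeability and limits. \emph{Mem. Amer. Math. Soc.} 287 (2023).

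\bibitem{DFKS} S.~Donoso, A.~Ferr\'e Moragues, A.~Koutsogiannis and W.~Sun. Decomposition of multicorrelation sequences and joint ergodicity. \emph{Ergodic Theory Dynam. Systems} 44 (2024).

\bibitem{Fr3} N.~Frantzikinakis. A multidimensional Szemer\'edi theorem for Hardy sequences of different growth. \emph{Trans. Amer. Math. Soc.} 367 (2015), 5653--5692.

\bibitem{Fr1} N.~Frantzikinakis. Multiple correlation sequences and nilsequences. \emph{Invent. Math.} 202 (2015), 875--892.

\bibitem{Fr2} N.~Frantzikinakis. Some open problems on multiple ergodic averages. \emph{Bull. Hellenic Math. Soc.} 60 (2016), 41--90.

\bibitem{FH} N.~Frantzikinakis and B.~Host. Weighted multiple ergodic averages and correlation sequences. \emph{Ergodic Theory Dynam. Systems} 38 (2018), 81--142.

\bibitem{FHK} N.~Frantzikinakis, B.~Host and B.~Kra. The polynomial multidimensional Szemer\'edi Theorem along shifted primes. \emph{Israel J. Math.} 194 (2013), 331--348.

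\bibitem{FK} N.~Frantzikinakis and B.~Kuca. Joint ergodicity for commuting transformations and applications to multiple recurrence. \emph{Invent. Math.} 239 (2025).

\bibitem{FS} N.~Frantzikinakis and D.~Sclosa. Multidimensional Szemer\'edi theorem for pairwise independent jointly intersective polynomials. arXiv:2610.18657.

\bibitem{Fu} H.~Furstenberg. The structure of distal flows. \emph{Amer. J. Math.} 85 (1963), 477--515.

\bibitem{Gl} S.~Glasner. Relatively invariant measures. \emph{Pacific J. Math.} 58 (1975), 393--410.

\bibitem{GT1} B.~Green and T.~Tao. Linear equations in primes. \emph{Ann. of Math.} 171 (2010), 1753--1850.

\bibitem{GT2} B.~Green and T.~Tao. The M\"obius function is strongly orthogonal to nilsequences. \emph{Ann. of Math.} 175 (2012), 541--566.

\bibitem{GTZ} B.~Green, T.~Tao and T.~Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math.} 176 (2012), 1231--1372.

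\bibitem{Gr} J.~Griesmer. \emph{Ergodic averages, correlation sequences, and sumsets}. Ph.D. thesis, The Ohio State University, 2009.

\bibitem{HK1} B.~Host and B.~Kra. Nonconventional ergodic averages and nilmanifolds. \emph{Ann. of Math.} 161 (2005), 397--488.

\bibitem{HK2} B.~Host and B.~Kra. Uniformity seminorms on $\ell^\infty$ and applications. \emph{J. Anal. Math.} 108 (2009), 219--276.

\bibitem{HKM} B.~Host, B.~Kra and A.~Maass. Nilsequences and a structure theorem for topological dynamical systems. \emph{Adv. Math.} 224 (2010), 103--129.

\bibitem{HSY} W.~Huang, S.~Shao and X.~Ye. Nil Bohr-sets and almost automorphy of higher order. \emph{Mem. Amer. Math. Soc.} 241 (2016).

\bibitem{Ko} A.~Koutsogiannis. Integer part polynomial correlation sequences. \emph{Ergodic Theory Dynam. Systems} 38 (2018), 1525--1542.

\bibitem{KKS} A.~Koutsogiannis, B.~Kuca and W.~Sun. Structure of 2-step nilpotent ergodic averages for distinct-degree polynomials. arXiv:2607.29368.

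\bibitem{KLMR} A.~Koutsogiannis, A.~N.~Le, J.~Moreira and F.~K.~Richter. Structure of multicorrelation sequences with integer part polynomial iterates along primes. \emph{Proc. Amer. Math. Soc.} 149 (2021), 209--216.

\bibitem{Ku} B.~Kuca. Joint ergodicity -- 40 years on. arXiv:2603.18974.

\bibitem{Le} A.~N.~Le. Nilsequences and multiple correlations along subsequences. \emph{Ergodic Theory Dynam. Systems} 40 (2020), 1634--1654.

\bibitem{L98} A.~Leibman. Multiple recurrence theorem for measure preserving actions of a nilpotent group. \emph{Geom. Funct. Anal.} 8 (1998), 853--931.

\bibitem{L02} A.~Leibman. Polynomial mappings of groups. \emph{Israel J. Math.} 129 (2002), 29--60, with erratum.

\bibitem{L05} A.~Leibman. Pointwise convergence of ergodic averages for polynomial actions of $\Z^d$ by translations on a nilmanifold. \emph{Ergodic Theory Dynam. Systems} 25 (2005), 215--225.

\bibitem{L10} A.~Leibman. Multiple polynomial correlation sequences and nilsequences. \emph{Ergodic Theory Dynam. Systems} 30 (2010), 841--854.

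\bibitem{L15} A.~Leibman. Nilsequences, null-sequences, and multiple correlation sequences. \emph{Ergodic Theory Dynam. Systems} 35 (2015), 176--191.

\bibitem{Leng} J.~Leng. Structured extensions and multi-correlation sequences. arXiv:2406.07038.

\bibitem{Liu} Z.~Liu. Norm convergence of generalized polynomial ergodic averages. arXiv:2612.02228.

\bibitem{TT} T.~Tao and J.~Ter\"av\"ainen. The structure of logarithmically averaged correlations of multiplicative functions, with applications to the Chowla and Elliott conjectures. \emph{Duke Math. J.} 168 (2019), 1977--2027.

\bibitem{W} M.~Walsh. Norm convergence of nilpotent ergodic averages. \emph{Ann. of Math.} 175 (2012), 1667--1688.

\bibitem{ZK} P.~Zorin-Kranich. A nilpotent IP polynomial multiple recurrence theorem. \emph{J. Anal. Math.} 123 (2014), 183--225.

\end{thebibliography}

\end{document}
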